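\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{A Uniform Tits Alternative for $CAT(0)$ $2$-Complexes with Rational Angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We study how quickly free subgroups appear in groups acting on $CAT(0)$ $2$-complexes. Suppose all angles of the complex are multiples of $\pi/q$ and all cell stabilizers have order at most $M$. We show that if a finite set does not generate a virtually abelian group, then two words in it of length at most $N(q,M)$ generate a free group of rank two. This gives uniform exponential growth for the cocompact lattices of all $2$-dimensional Euclidean buildings, including the exotic ones. We prove the same alternative for all $2$-dimensional Artin groups.}

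\section{Introduction}

We study finite sets of automorphisms of $CAT(0)$ $2$-complexes. A $CAT(0)$ piecewise Euclidean polygonal complex is \emph{$q$-rational} if it has finitely many isometry types of cells and all its corner angles are multiples of $\pi/q$. It need not be locally finite.

Call a finite subset $S$ of a group \emph{$N$-free} if two words of length at most $N$ in $S\cup S^{-1}$ form a basis of a free group of rank two. In that case the growth rate of $\langle S\rangle$ with respect to $S$ is at least $3^{1/N}$. We are interested in bounds on $N$ that do not depend on $S$. They bear on an open problem: does every $CAT(0)$ group that is not virtually abelian have \emph{uniform exponential growth}, that is, growth rate bounded away from $1$ over all finite generating sets?

Uniform exponential growth is known, apart from the obvious exceptions, for hyperbolic groups (\cite{Ko}), for linear groups (\cite{EMO}, and \cite{BG} for $N$-freeness) and for virtually torsion-free hierarchically hyperbolic groups (\cite{ANS}). In dimension two, A. Kar and M. Sageev (\cite{KS}) proved it for groups acting freely on $CAT(0)$ square complexes. R. Gupta, K. Jankiewicz and T. Ng (\cite{GJN}) removed the freeness assumption. Both proofs use hyperplanes and produce free semigroups. For general $CAT(0)$ $2$-complexes with cell stabilizers of bounded order, D. Osajda and P. Przytycki (\cite{OP}) proved the Tits alternative, with no bound on word length.

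Our main result needs only the following condition on an action of a group $G$.

\medskip\noindent
$(H_M)$\quad The stabilizer of each $2$-cell has order at most $M$. The pointwise stabilizer of each edge contains at most $M$ elements of any conjugacy class of $G$.

\begin{Th}\label{main}
For all $q$ and $M$ there is $N=N(q,M)$ with the following property. Let $G$ act on a $q$-rational complex by cellular isometries, and suppose $(H_M)$ holds. Then every finite $S\subset G$ is $N$-free, unless $\langle S\rangle$ preserves a point, a line or a flat plane.
\end{Th}

Some condition on stabilizers is necessary, as the action of $BS(1,2)$ on its Bass--Serre tree shows.

\begin{Cor}\label{proper}
Let $G$ act on a $q$-rational complex with all cell stabilizers of order at most $M$. Then every finite $S\subset G$ either generates a virtually abelian group or is $N(q,M)$-free. In particular, the finitely generated subgroups of $G$ that are not virtually abelian have uniform exponential growth, with a common bound.
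\end{Cor}

This applies to nonpositively curved triangles of finite groups, and to groups acting geometrically on $CAT(0)$ complexes made of regular polygons. Every $2$-dimensional Euclidean building is $12$-rational, so for its cocompact lattices $N$ depends only on $M$. Lattices in exotic $\tilde A_2$-buildings have property (T) and are not linear (\cite{BCL}), so neither hyperplanes nor matrices are available for them. To our knowledge their uniform exponential growth was not known.

A. Martin (\cite{Ma}) proved the Tits alternative for $2$-dimensional Artin groups. We obtain its uniform version.

\begin{Cor}\label{artin}
For each $m$ there is $N$ such that, in a $2$-dimensional Artin group whose finite labels are at most $m$, every finite subset either generates a virtually abelian group or is $N$-free.
\end{Cor}

We do not treat irrational angles. The proof is by compactness and gives no explicit value of $N$.

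The key idea is taken from X. Xie (\cite{X}). In a square complex, a geodesic that never bends makes a constant angle with the edges, up to sign and modulo $\pi/2$. Xie deduced a lower bound on the angles between certain geodesics, and used it to play ping-pong with high powers of two given isometries. We use the same rigidity to stop small errors from accumulating along a broken geodesic. This is what makes the word length independent of the isometries. Given a sequence of counterexamples, we form a limit group $\Gamma$ acting on ultralimits of the complexes, and prove:

\medskip\noindent
{\bf Theorem \ref{drift}.} \emph{If a subgroup of $\Gamma$ acts on a limit space, then every finitely supported symmetric random walk on it has zero drift.}

\medskip
A theorem of H. Izeki (\cite{I}) then gives a flat subspace or a point at infinity that is invariant under $\Gamma$. Izeki's theorem was combined with ultralimits by Izeki and A. Karlsson (\cite{IK}), and ultralimits were applied to uniform growth in \cite{BF}. Invariant planes are handled by the local homology argument behind the support sets of \cite{X} (see also \cite{BKS}). Invariant lines are harder, because the action transverse to the line may be too small to be seen in the limit. The rigidity of angles lets us recover it exactly.

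\medskip\noindent
{\bf Theorem \ref{line}.} \emph{Suppose a finite index subgroup of $\Gamma$ acts on a limit space and acts on a line in it by translations, not all trivial. Then $\Gamma$ is virtually nilpotent.}

\medskip
Section \ref{pre} collects facts on slopes, disc diagrams and limits. In Section \ref{free} we prove Theorem \ref{drift}. Sections \ref{planes} and \ref{lines} treat invariant planes and invariant lines. Theorem \ref{main} and its corollaries are proved in Section \ref{end}.

\section{Preliminaries}\label{pre}

In this section we fix notation and state the results that we quote. Our general reference is \cite{BH}.

\subsection{Rational Complexes}

Let $X$ be a $q$-rational complex and put $\delta=\pi/q$. An \emph{automorphism} is a cellular isometry. A \emph{flat subspace} is a point or an isometrically embedded line or plane. The link of $x\in X$ is a graph with path metric $d_x$ and no embedded loop shorter than $2\pi$. We have $\angle_x=\min\{\pi,d_x\}$.

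The space $X$ is complete, and each geodesic segment is a finite union of straight segments in cells (\cite[I.7]{BH}). Each automorphism fixes a point or has an axis (\cite{Br}). There is $r_X>0$ such that each ball of radius $r_X$ lies in the open star of a vertex of the barycentric subdivision. Hence automorphisms that move one and the same point by less than $r_X$ have a common fixed point.

A direction in a $2$-cell is \emph{marked} if its angles with the sides of the cell lie in $\delta\Z$. When two cells are unfolded along a common edge, their marked directions agree.

\begin{Def}
The \emph{slope} of a direction in a $2$-cell is its angle with the nearest marked direction. A direction along an edge has slope $0$.
\end{Def}

Slope takes values in $[0,\delta/2]$, is $1$-Lipschitz on each link, and is preserved by automorphisms. The two directions of a geodesic at a point other than a vertex have the same slope. In an isometrically embedded flat disc or strip the marked directions are parallel, so parallel segments in it have the same slope.

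\subsubsection*{}\vspace{-10mm}
\subsection{Disc Diagrams}

Let $c$ be a simple closed broken geodesic in $X$. Subdivide finitely many cells so that $c$ is an edge loop, and take a van Kampen diagram $D\to X$ for $c$ of least area. Then $D$ is a piecewise Euclidean disc, and the induced maps on links are immersions (see \cite{MW}). The \emph{turning} at a point of $\partial D$ is $\pi$ minus the angle of $D$ there. We say $D$ is \emph{flat} if all its interior cone angles are $2\pi$.

\begin{Le}\label{disc}
\emph{(i)} Each interior cone angle of $D$ is a multiple of $\delta$ and is at least $2\pi$. The angle at a boundary point is at least the link distance between the two directions of $c$ there.

\emph{(ii)} The total turning of $\partial D$ is $2\pi+\sum(\text{cone angle}-2\pi)$, the sum being over interior points. So $D$ is flat if the total turning is less than $2\pi+\delta$.

\emph{(iii)} On any arc of $\partial D$ there is a piecewise constant real function $\theta$ whose jumps are the turnings and whose distance to $\delta\Z$ is the slope.

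\emph{(iv)} If $D$ is flat, its marked directions are parallel, and any Euclidean disc or convex polygon in $D$ maps isometrically into $X$.
\end{Le}

\begin{proof}
An immersed loop in a link has length in $\delta\Z$ and at least $2\pi$. This gives (i), and (ii) is the Gauss--Bonnet formula. For (iii), orient $D$ and let $\theta$ be a lift to $\R$ of the signed angle, modulo $\delta$, from the marked directions to the tangent of $\partial D$. For (iv), an immersed circle of length $2\pi$ in a link is isometrically embedded. So straight segments in the interior of $D$ map to local geodesics, which are geodesics.
\end{proof}

\subsection{Limit Groups and Limit Spaces}\label{limits}

In Sections \ref{free}--\ref{lines} we fix $q$, $M$, $k$ and the following data. For each $n$, a group $G_n$ acts on a $q$-rational complex $X_n$ and satisfies $(H_M)$, and $S_n=\{s_{1,n},\dots,s_{k,n}\}\subset G_n$ is \emph{not} $n$-free.

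Fix a nonprincipal ultrafilter. Limits, the symbol $o(1)$, and the words ``bounded'' and ``almost every'' (a.e.) refer to it. Let $\Gamma$ be the subgroup of the ultraproduct of the $G_n$ generated by the $k$ elements $(s_{i,n})_n$. Each $g\in\Gamma$ is represented by a sequence $g_n$ of bounded word length. So if $g,h\in \Gamma$, then for a.e.\ $n$ the pair $g_n,h_n$ is not a free basis.

A \emph{limit space} is an ultralimit $Z=\lim(X_n,d/\lambda_n,x_n)$, for any scales $\lambda_n>0$ and base points $x_n$. A subgroup $H<\Gamma$ \emph{acts} on $Z$ if $d(x_n,g_nx_n)/\lambda_n$ is bounded for each $g\in H$. When working in one limit space we rescale $X_n$ so that $\lambda_n=1$. A limit space is a complete $CAT(0)$ space whose geometric and telescopic dimensions are at most two (\cite{Kl}, \cite{CL}). In particular, if $Y\times\R$ is a convex subset of it, then $Y$ is an $\R$-tree.

We write $H'$ for the commutator subgroup of $H$.

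\begin{Le}\label{fc}
Suppose $\Gamma_1<\Gamma$ has finite index and each element of $\Gamma_1'$ has finitely many conjugates in $\Gamma_1$. Then $\Gamma$ is virtually nilpotent.
\end{Le}

\begin{proof}
As $\Gamma_1$ is finitely generated, $\Gamma_1'$ is generated by finitely many conjugacy classes. So its centralizer in $\Gamma_1$ has finite index. This centralizer is nilpotent of class at most two.
\end{proof}

\subsection{Random Walks and Trees}

Let $H$ act on a metric space $Z$, and let $\mu$ be a finitely supported symmetric probability measure on $H$. Let $h_m$ be the product of $m$ independent elements with law $\mu$. By Kingman's theorem, $d(z,h_mz)/m$ converges in probability to a constant, the \emph{drift}.

\begin{Th}[H. Izeki \cite{I}]\label{izeki}
Let $Z$ be a complete $CAT(0)$ space of finite telescopic dimension, and suppose the support of $\mu$ generates $H$. If the drift is zero and $H$ fixes no point at infinity, then $H$ preserves a convex subset isometric to a Euclidean space, possibly a point.
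\end{Th}

\begin{Th}[M. Culler and J. Morgan \cite{CM}]\label{cm}
Let a finitely generated group act on an $\R$-tree without a fixed point. Then either a subgroup of index at most two fixes an end, or the group contains a free group of rank two with quasi-isometrically embedded orbits.
\end{Th}

We also use Helly's theorem (\cite{Kl}). Finitely many closed convex subsets of $X$ have a common point if any three of them do. For subtrees of a tree, two suffice.

\section{Free Subgroups}\label{free}

Here we show that positive drift in a limit space would produce short free bases in $G_n$. Put $\epsilon=\delta/20$.

\subsection{Broken Geodesics}

In the Euclidean plane, a broken geodesic with small turnings can close up. This cannot happen if the slopes at its corners are nearly equal.

\begin{Le}\label{straight}
Let $\sigma\in[0,\delta/2]$, and let $c$ be a broken geodesic in a $q$-rational complex. Suppose that at each corner the two directions of $c$ are at link distance at least $\pi-2\epsilon$ and have slopes within $2\epsilon$ of $\sigma$. Then $c$ is injective.
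\end{Le}

\begin{proof}
Otherwise a subpath of $c$ is a simple loop. Let $D$ be a diagram for it. The turning at the base point of the loop is at most $\pi$. So by Lemma \ref{disc} the function $\theta$ increases by at least $\pi\ge\delta$ along the rest of $\partial D$.

The function $\theta$ jumps upward only at corners of $c$. Such a jump has size at most $2\epsilon$ and starts within $2\epsilon$ of the set $E=\pm\sigma+\delta\Z$. So it stays within $4\epsilon<\delta/4$ of $E$. The gaps of $E$ have lengths $2\sigma$ and $\delta-2\sigma$, so some coset of $\delta\Z$ lies at distance at least $\delta/4$ from $E$. No upward jump reaches or crosses this coset. Hence $\theta$ cannot increase by $\delta$, a contradiction.
\end{proof}

\subsection{Vanishing of the Drift}

\begin{Th}\label{drift}
If a subgroup of $\Gamma$ acts on a limit space, then every finitely supported symmetric random walk on it has zero drift.
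\end{Th}

The use of independent random words below is familiar from Schottky sets in hyperbolic spaces. The passage to midpoints is borrowed from \cite{KLP}.

\begin{proof}
Suppose the drift is $\lambda>0$, and let $z$ be the base point. Let $\eta>0$ be small. Take $31$ independent copies $w_i$ of $h_m$ and put $r=\lambda m$. For $i\ne j$ and any signs, $w_i^{\pm1}w_j^{\pm1}$ has the law of $h_{2m}$. So for large $m$ we can choose the $w_i$ such that, for $i\neq j$ and any signs,
\[
|d(z,w_iz)-r|<\eta r,\qquad d(w_i^{\pm1}z,w_j^{\pm1}z)>(2-\eta)r .
\]
For a.e.\ $n$ the same inequalities hold in $X_n$ at $x=x_n$. Fix such an $n$ and drop it from the notation.

On the segment from $x$ to $w_ix$ choose a point $m_i$ that is not a vertex and is within $\eta r$ of the midpoint. The segment has a slope at $m_i$. Four of these $31$ slopes lie in an interval of length $\epsilon$. Say they belong to $i=1,2,3,4$, and let $\sigma$ be one of them.

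Consider a word $v_1v_2\cdots$ in $w_1^{\pm1},\dots,w_4^{\pm1}$ in which consecutive letters have different indices. Put $y_j=v_1\cdots v_jx$. The segment $y_{j-1}y_j$ is a translate of one of our four segments, possibly reversed. Let $p_j$ be the corresponding translate of $m_i$. Since $d(y_{j-1},y_{j+1})>(2-\eta)r$, the three distances $d(p_j,y_j)$, $d(y_j,p_{j+1})$, $d(p_j,p_{j+1})$ equal $r/2$, $r/2$, $r$ up to $O(\eta)r$. If $\eta$ is small in terms of $\epsilon$, comparison gives
\[
\angle_{p_j}(y_j,p_{j+1})<\epsilon,\qquad\text{and likewise}\qquad \angle_{p_j}(y_{j-1},p_{j-1})<\epsilon .
\]
So the broken geodesic $p_1p_2\cdots$ satisfies the hypotheses of Lemma \ref{straight}, and it is injective.

Apply this to the powers of a nonempty cyclically reduced word in $w_1w_2$ and $w_3w_4$. We see that the word is nontrivial in $G_n$. Thus $w_1w_2$ and $w_3w_4$ form a free basis. The same four indices work for a.e.\ $n$, which contradicts the choice of the $S_n$.
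\end{proof}

\section{Groups Preserving a Plane}\label{planes}

In this section we show that translations of a plane in a limit space come from exact translations of flat discs in the complexes.

\subsection{Flat Discs}

\begin{Le}\label{flat}
Let $\Pi$ be a flat plane or half-plane in a limit space $Z$. Let $T\subset\Gamma$ be a finite set of elements that act on $Z$, preserve $\Pi$, and act on $\Pi$ by translations. Then for a.e.\ $n$ there is a flat disc $F_n\subset X_n$ at bounded distance from $x_n$ with the following property. For each $g\in T$, the element $g_n$ maps the concentric disc of half the radius into $F_n$ by a translation. Its length is less than a tenth of the radius and converges to the length of the translation $g$.
\end{Le}

\begin{proof}
Take $r$ much larger than the lengths of the translations. Take a square $p_1p_2p_3p_4$ of side $4r$ in the interior of $\Pi$. We approximate it in $X_n$ as follows. Approximate a prolongation of $p_1p_2$ in both directions by a geodesic, and choose approximations of $p_1$ and $p_2$ on it. From the second of these draw a geodesic approximating a prolongation of $p_2p_3$, and choose an approximation of $p_3$ on it. Do the same for $p_4$, and close up.

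At each corner one of the two sides extends past the corner. By comparison, the extension makes an angle at most $\pi/2+o(1)$ with the other side. So the angle at the corner is at least $\pi/2-o(1)$. The quadrilateral is therefore simple. By Lemma \ref{disc}, a diagram $D_n$ for it is flat, its corner angles are $\pi/2+o(1)$, and the total turning along its sides is $o(1)$. So the development of $D_n$ in the plane is an immersion whose boundary is a simple curve close to a square. Hence it is an embedding.

The maps $D_n\to X_n$ converge to a $1$-Lipschitz map from the square to $Z$ that is the inclusion on the boundary. Such a map sends chords to geodesics, so it is the inclusion. Let $F_n$ be the image of the central disc of radius $r$ in $D_n$. It is flat by Lemma \ref{disc}(iv).

Let $B_n\subset F_n$ be the concentric disc of radius $3r/4$, and let $g\in T$. The flat disc $g_nB_n$ has the same limit as some round disc $B_n'\subset F_n$. Their boundary circles are joined by an annulus within distance $o(1)$ of them. The two discs and the annulus form a $2$-cycle, which is null-homologous in $X_n$.

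Let $y\in g_nB_n$ be within $r/2$ of the center and in an open $2$-cell. The disc $g_nB_n$ generates $H_2(X_n,X_n-\{y\})=\Z$, and the annulus misses $y$. Hence $y\in B_n'$. Such points $y$ are dense, so $g_n$ maps the central disc of radius $r/2$ into $F_n$.

This map is a Euclidean isometry preserving the marked directions. So its linear part lies in a fixed finite group. The linear part also converges to the identity, so it is the identity for a.e.\ $n$.
\end{proof}

Notice that if the translation by $g_n$ is nonzero, then the segment through the center of $F_n$ in its direction lies on an axis of $g_n$. This axis has constant slope.

\subsection{Finite Conjugacy Classes}

\begin{Prop}\label{plane}
Let $\Gamma_1<\Gamma$ have finite index, and suppose $\Gamma_1'$ acts on a limit space $Z$. Suppose each finite subset of $\Gamma_1'$ acts by translations on some flat plane or half-plane in $Z$. Then $\Gamma$ is virtually nilpotent.
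\end{Prop}

\begin{proof}
Let $T$ be a finite set of $\Gamma_1$-conjugates of some $c\in\Gamma_1'$. Apply Lemma \ref{flat} to $T$. For a.e.\ $n$ the elements $g_n$, $g\in T$, are distinct and conjugate in $G_n$.

If $c_n$ fixes a point, all their translation vectors are zero. Otherwise each vector has length equal to the translation length of $c_n$. The vectors also have the same slope, since two distinct axes of an isometry bound a flat strip. So there are at most $4q$ vectors. Two elements with the same vector differ by an element that stabilizes a fixed $2$-cell meeting the center of $F_n$. Hence $|T|\le4qM$, and Lemma \ref{fc} applies.
\end{proof}

\begin{Cor}\label{tree}
Let a finite index subgroup $\Gamma_0<\Gamma$ act on an $\R$-tree $Y$ without a fixed point. Suppose $\Gamma_0'$ acts on a limit space and preserves a convex subset $Y\times\R$, where it acts by the given action on $Y$ and by translations on $\R$. Then $\Gamma$ is virtually nilpotent.
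\end{Cor}

\begin{proof}
Suppose $\Gamma_0$ contains a free group of rank two with quasi-isometrically embedded orbits in $Y$. Then so does $\Gamma_0'$. The simple random walk on the latter free group has positive drift, contrary to Theorem \ref{drift}.

So by Theorem \ref{cm} a subgroup $\Gamma_1<\Gamma_0$ of index at most two fixes an end of $Y$. Each finite subset of $\Gamma_1'$ fixes pointwise a ray toward this end. It acts by translations on the product of this ray with $\R$. Now apply Proposition \ref{plane}.
\end{proof}

\section{Groups Preserving a Line}\label{lines}

This section is devoted to the following result.

\begin{Th}\label{line}
Suppose a finite index subgroup of $\Gamma$ acts on a limit space and acts on a line in it by translations, not all trivial. Then $\Gamma$ is virtually nilpotent.
\end{Th}

Call the subgroup $\Gamma_0$, the space $Z$ and the line $\ell$. Take the base point of $Z$ on $\ell$. Fix $a\in\Gamma_0$ that translates $\ell$ by $\tau>0$.

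\subsubsection*{}\vspace{-10mm}
\subsection{A Nearby Axis}

\begin{Le}\label{axis}
For a.e.\ $n$ the isometry $a_n$ has an axis $A_n$, at bounded distance from $x_n$.
\end{Le}

\begin{proof}
Let $d_n$ be the distance from $x_n$ to the nonempty set $\mathrm{Min}(a_n)$ of points of least displacement. Suppose $d_n\to\infty$. The shortest segments from $x_n$ to $\mathrm{Min}(a_n)$ converge to a ray $c$. By convexity, $a$ moves the points of $c$ by at most $\tau$. So $c$ lies in $\mathrm{Min}(a)=Y'\times\R$.

The function $b(y)=\lim\,(d(y_n,\mathrm{Min}(a_n))-d_n)$ is $1$-Lipschitz and $a$-invariant, and $b(c(t))=-t$. It is bounded on each bounded neighborhood of $\ell$, so $c$ leaves all such neighborhoods. Hence $c$ projects onto a ray in $Y'$, and $a$ translates a flat half-plane. By Lemma \ref{flat}, $a_n$ has an axis at bounded distance from $x_n$. This is a contradiction.

So $d_n$ is bounded. Since $a$ moves each point of $Z$ by at least $\tau$, the least displacement of $a_n$ converges to $\tau$. The lemma follows.
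\end{proof}

The lines $A_n$ converge to an axis of $a$, which is parallel to $\ell$.

\subsection{Long Segments}

\begin{Def}
A \emph{long segment} is a sequence $\gamma$ of geodesics $\gamma_n:[-R_n,R_n]\to X_n$, with $R_n\to\infty$, that converges to a line parallel to $\ell$ with the same orientation. It has \emph{constant slope} $(\sigma_n)$ if for a.e.\ $n$ all directions of $\gamma_n$ have slope $\sigma_n$. Long segments $\gamma$ and $\gamma'$ are \emph{parallel} if, for each $R$, the function $t\mapsto d(\gamma_n(t),\gamma_n')$ is constant on $[-R,R]$ for a.e.\ $n$.
\end{Def}

We freely replace $R_n$ by a sequence that tends to infinity more slowly. The group $\Gamma_0$ acts on the set of long segments, and the axes $A_n$ give a long segment $A$.

For parallel $\gamma$ and $\gamma'$, write $w_n(\gamma,\gamma')$ for the constant distance. By \cite[II.2.12]{BH}, $\gamma_n$ and $\gamma_n'$ span arbitrarily long flat rectangles of that width, or coincide if the width is zero. So parallelism is symmetric. The lengthwise segments of these rectangles form long segments, which we say lie \emph{between} $\gamma$ and $\gamma'$.

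\begin{Le}\label{wedge}
Let $\gamma$ and $\gamma'$ be long segments that are not parallel.

\emph{(i)} If $\gamma=A$, then $A$ has constant slope.

\emph{(ii)} If both have constant slope $(\sigma_n)$, then $\sigma_n\notin\{0,\delta/2\}$ for a.e.\ $n$, and there is a long segment of constant slope $0$ or $\delta/2$.
\end{Le}

\begin{proof}
Choose $C$ and $R_n\to\infty$ so that $\gamma_n([-R_n,R_n])$ is within $C$ of both $\gamma_n'$ and $A_n$. The convex function $f(t)=d(\gamma_n(t),\gamma_n')$ is nonconstant on some fixed interval $[-R,R]$. So we may assume it is strictly increasing, and hence positive, on $(R,R_n]$; the other case is symmetric. Since $0\le f\le C$, its one-sided derivatives on $[-R_n/2,R_n/2]$ are $o(1)$.

Consider the quadrilateral whose vertices are $\gamma_n(R+1)$, $\gamma_n(R_n/2)$ and their projections to $\gamma_n'$. The angles at the projections are at least $\pi/2$. The other two angles are at least $\pi/2-o(1)$, by the first variation formula. So the quadrilateral is simple. By Lemma \ref{disc}, a diagram $D$ for it is flat, its corner angles are $\pi/2+o(1)$, and the total turning along its sides is $o(1)$.

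Develop $D$ in the plane. The two long sides become nearly horizontal graphs over a common interval whose length tends to infinity. The part of $D$ over this interval is the region between the graphs. Orient both long sides forward, and let $\theta$ and $\theta'$ be their angles with one marked direction. These functions are monotone, because the angles of $D$ along a geodesic side are at least $\pi$. All their values lie in one interval $J$ of length $o(1)$. Notice that $J$ contains at most two numbers at a given distance from $\delta\Z$.

(i) Let $\tau_n$ be the translation length of $a_n$. For generic $t$ the numbers $\theta(t)$, $\theta(t+\tau_n)$, $\theta(t+2\tau_n)$ have the same distance from $\delta\Z$. So two consecutive ones are equal. By monotonicity $\theta$ is constant along a full period, and $A_n$ has constant slope.

(ii) Each of $\theta$, $\theta'$ takes at most two values. So both are constant over an interval whose length tends to infinity, and $D$ contains a long trapezoid. Its long sides are not parallel, since otherwise $f$ would be constant on an interval by Lemma \ref{disc}(iv). So their directions are two distinct elements of $J\cap(\pm\sigma_n+\delta\Z)$. One lies in $\sigma_n+\delta\Z$ and the other in $-\sigma_n+\delta\Z$, and these cosets differ. Thus $\sigma_n\notin\{0,\delta/2\}$, and the average of the two directions lies in $\frac{\delta}{2}\Z$.

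The bisector of the long sides of the trapezoid is therefore a geodesic of constant slope $0$ or $\delta/2$. Its length tends to infinity, and it stays at bounded distance from $A_n$. Move its midpoint to bounded distance from $x_n$ by a power of $a_n$. This gives the required long segment.
\end{proof}

\begin{Prop}\label{family}
There is a nonempty $\Gamma_0$-invariant family $\cL$ of pairwise parallel long segments that contains every long segment between two of its members.
\end{Prop}

\begin{proof}
Suppose $A$ does not have constant slope. By Lemma \ref{wedge}(i), all its translates are parallel to it. The widths are zero, since a flat rectangle along a period of $A_n$ would make the slope constant. Let $\cL$ consist of the long segments that coincide with $A$ on bounded intervals.

Suppose $A$ has constant slope $(\sigma_n)$. Let $\cL$ be the family of all long segments with this constant slope. If two of them are not parallel, Lemma \ref{wedge}(ii) gives a long segment of constant slope $0$ or $\delta/2$. Use that slope instead. By the same lemma, the members of the new family are pairwise parallel.
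\end{proof}

\subsection{The Transverse Tree}

Let $\Lambda$ be the ultrapower of $\R$, which is an ordered field. Regard $w=(w_n)$ as a $\Gamma_0$-invariant function $\cL\times\cL\to\Lambda$, and identify members of $\cL$ at distance zero. See \cite{Ch} for the basic properties of $\Lambda$-trees.

\begin{Le}
$(\cL,w)$ is a $\Lambda$-tree.
\end{Le}

\begin{proof}
The long segments between two members form a geodesic joining them. It suffices to show that triangles made of these geodesics are tripods.

Let $\gamma,\gamma',\gamma''\in\cL$. The perpendiculars from $\gamma_n(0)$ to $\gamma_n'$ and to $\gamma_n''$ share a maximal initial segment, ending at a point $z$. Each of the two rectangles contains a lengthwise segment through $z$. These give members of $\cL$ that are parallel and meet, so they are the same member $\beta$. If $\beta$ is $\gamma'$ or $\gamma''$, we are done.

Otherwise the rectangles from $\beta$ to $\gamma'$ and from $\beta$ to $\gamma''$ give two arcs of length $\pi$ in the link of $z$. Both arcs join the two directions of $\beta_n$, and their midpoints differ. So they form a circle of length $2\pi$, and their midpoints are at distance $\pi$. The remaining parts of the two perpendiculars therefore form a geodesic, perpendicular to both $\gamma_n'$ and $\gamma_n''$. Thus $\beta$ lies between $\gamma'$ and $\gamma''$.
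\end{proof}

\noindent{\bf Proof of Theorem \ref{line}.}
Let $\Sigma$ be a finite generating set of $\Gamma_0$. Each $s\in\Sigma$ has a translation length $|s|\in\Lambda$ and a characteristic subtree $C_s\subset \cL$, with
\[
w(\gamma,s\gamma)=|s|+2w(\gamma,C_s).
\]
So the sublevel sets of this function are subtrees. For any two generators there is a least level at which their sublevel sets meet. By Helly's theorem, $\max_{s\in\Sigma}w(\gamma,s\gamma)$ attains its minimum on $\cL$. Let $\gamma$ be a minimizer and $\rho=(\rho_n)$ the minimum. The sequence $\rho_n$ is bounded.

For $s\in\Sigma$ there are bounded numbers $t_n(s)$ such that, for $t$ in any fixed bounded interval and a.e.\ $n$,
\[
d\big(s_n\gamma_n(t),\gamma_n(t+t_n(s))\big)\le\rho_n .
\]
An element $g\in\Gamma_0'$ is a word in $\Sigma$ in which each generator has exponent sum zero. Adding up the inequalities along this word gives a constant $C_g$ with
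\[
d\big(g_n\gamma_n(t),\gamma_n(t)\big)\le C_g\rho_n \tag{$*$}
\]
for bounded $t$ and a.e.\ $n$.

Suppose $\rho=0$. By $(*)$, any finite subset of $\Gamma_0'$ fixes pointwise a nondegenerate segment in $X_n$, for a.e.\ $n$. So it stabilizes a $2$-cell or fixes an edge pointwise. By $(H_M)$, each element of $\Gamma_0'$ has at most $M$ conjugates in $\Gamma_0$. Lemma \ref{fc} applies.

Suppose $\rho>0$. Let $Z'$ be the limit space with scales $\rho_n$ and base points $\gamma_n(0)$. By $(*)$, the group $\Gamma_0'$ acts on $Z'$. Consider the members $\gamma'\in\cL$ for which $w(\gamma,\gamma')/\rho$ is bounded, with the distance $\lim w_n/\rho_n$. After identifying members at distance zero we obtain an $\R$-tree $Y$. The whole group $\Gamma_0$ acts on $Y$. By the minimality of $\rho$, each point of $Y$ is moved at least $1$ by some generator, so there is no fixed point.

The members of $\cL$ just considered converge in $Z'$ to parallel lines, whose union is a convex subset $Y\times\R$. The group $\Gamma_0'$ acts on it by the given action on $Y$ and by translations on $\R$. Corollary \ref{tree} completes the proof. \qed

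\section{Proof of the Main Theorem}\label{end}

We prove Theorem \ref{main} first for sets of bounded cardinality and then in general.

\subsection{Invariant Flat Subspaces}

Let $X$ be a $q$-rational complex.

\begin{Le}\label{unique}
Let $H$ be a group of automorphisms of $X$ that preserves a flat subspace, and let $d$ be the least dimension of such a subspace. If $d=1$, then $H$ contains a hyperbolic isometry, and every $H$-invariant line is an axis of it. If $d=2$, the invariant plane is unique.
\end{Le}

\begin{proof}
If $d=1$, some element translates an invariant line nontrivially. It has no fixed point, so it translates every invariant line.

A group of isometries of the plane that preserves no point or line contains two independent translations. So if $d=2$, the distance to a second invariant plane is bounded, hence constant, on the first. This constant is zero because $X$ has dimension two.
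\end{proof}

\begin{Le}\label{nilp}
A finitely generated virtually nilpotent group of automorphisms of $X$ preserves a flat subspace.
\end{Le}

\begin{proof}
We use induction along a subnormal series with finite or cyclic quotients. Let $H\lhd K$ be consecutive terms, and suppose $H$ preserves a flat subspace of least dimension $d$.

If $d=0$, then $K/H$ acts on the closed convex fixed set of $H$, where it has a fixed point or an axis. If $d=1$, the $H$-invariant lines are parallel and form a convex set $Y\times\R$, with $Y$ an $\R$-tree. The group $K/H$ preserves a point or a line in $Y$. If $d=2$, then $K$ preserves the unique $H$-invariant plane.
\end{proof}

\subsection{Sets of Bounded Cardinality}

\begin{Prop}\label{bounded}
For each $k$, Theorem \ref{main} holds for sets with at most $k$ elements, with a constant $N(q,M,k)$.
\end{Prop}

\begin{proof}
Otherwise there are $X_n,G_n,S_n$ as in Section \ref{limits} such that $\langle S_n\rangle$ preserves no flat subspace. We claim that $\Gamma$ is virtually nilpotent. Granting this, $\Gamma$ is finitely presented, so $\langle S_n\rangle$ is a quotient of $\Gamma$ for a.e.\ $n$. This contradicts Lemma \ref{nilp}.

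To prove the claim, put
\[
\lambda_n=\inf_{x\in X_n}\max_{s\in S_n}d(x,sx).
\]
As $\langle S_n\rangle$ has no fixed point, $\lambda_n\ge r_{X_n}>0$. Choose $x_n$ where the maximum is at most $2\lambda_n$. Then $\Gamma$ acts on the resulting limit space $Z$. It fixes no point of $Z$, nor of any other limit space with these scales. By Theorems \ref{drift} and \ref{izeki}, $\Gamma$ preserves a line, a plane or a point at infinity of $Z$.

If $\Gamma$ preserves a line, a subgroup of index at most two acts on it by translations, not all trivial. Theorem \ref{line} applies.

If $\Gamma$ preserves a plane, let $\Gamma_1$ be the subgroup preserving its orientation. Then $\Gamma_1'$ acts on the plane by translations, and Proposition \ref{plane} applies.

Suppose $\Gamma$ fixes the endpoint of a ray. The displacements of the generators are bounded along the ray. Approximating longer and longer initial segments of it, we find geodesic segments in $X_n/\lambda_n$ whose lengths tend to infinity and along which these displacements are uniformly bounded. Take their midpoints as new base points. The new limit space contains a line on which each generator has bounded displacement. So $\Gamma$ preserves the parallel set $Y\times\R$ of this line and acts on $\R$ by translations. If $\Gamma$ fixes a point of $Y$, apply Theorem \ref{line}. If not, apply Corollary \ref{tree}.
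\end{proof}

\subsection{Arbitrary Finite Sets}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $N=N(q,M,6)$, and suppose $S$ is not $N$-free. By Proposition \ref{bounded}, any six elements of $S$ preserve a common flat subspace. We show that all of $S$ does.

If any three elements of $S$ have a common fixed point, then so does $S$, by Helly's theorem. So let $T\subset S$ have at most three elements and no common fixed point.

Suppose that for some $s,s'\in S$ the group $H=\langle T,s,s'\rangle$ preserves no line. By Lemma \ref{unique} it preserves a unique plane $F$. For each $s''\in S$ the group $\langle H,s''\rangle$ preserves a flat subspace, which must be $F$. So $\langle S\rangle$ preserves $F$.

Otherwise every $\langle T,s,s'\rangle$ preserves a line. By Lemma \ref{unique}, all these lines are axes of one hyperbolic element of $\langle T\rangle$. So $\langle S\rangle$ preserves their common parallel set $Y\times\R$. Any two elements of $S$ have a common fixed point in the tree $Y$. By Helly's theorem $\langle S\rangle$ fixes a point of $Y$, and so it preserves a line. \qed

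\medskip\noindent{\bf Proof of Corollary \ref{proper}.}
Condition $(H_M)$ holds. Suppose $\langle S\rangle$ preserves a flat subspace $E$. The elements that move a given point of $E$ by less than $r_X$ have a common fixed point, so there are at most $M$ of them. Hence $\langle S\rangle$ acts on $E$ discretely and with finite kernel. By Bieberbach's theorem it is finite-by-(virtually abelian). Being finitely generated, it is virtually abelian. \qed

\medskip\noindent{\bf Proof of Corollary \ref{artin}.}
A $2$-dimensional Artin group $G$ acts on its modified Deligne complex, which is $CAT(0)$ in the Moussong metric (\cite{CD}). The $2$-cells are right triangles with an angle $\pi/(2m_{st})$, where $m_{st}$ is a finite label. So the complex is $q$-rational for $q=2\,m!$.

Cell stabilizers fix their cells pointwise. The stabilizers of $2$-cells are trivial. An edge stabilizer is trivial or is generated by a conjugate of a standard generator. The homomorphism $G\to\Z$ sending each standard generator to $1$ is injective on edge stabilizers and constant on conjugacy classes. So $(H_1)$ holds, and Theorem \ref{main} applies. It remains to treat the case where $\langle S\rangle$ preserves a flat subspace $E$.

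If $E$ is a point, then $\langle S\rangle$ lies in a cyclic group or a dihedral Artin group. A dihedral Artin group acts freely on the product of a tree and a line, preserving a square complex structure. So Corollary \ref{proper} applies with $q=2$ and $M=1$.

If $E$ is a line or a plane, choose a small open subset of $E$ inside one open cell. An element that moves this subset little enough stabilizes the cell, and so acts trivially on $E$. Thus $\langle S\rangle$ has discrete image in the isometry group of $E$. The kernel is trivial if $E$ is a plane, and cyclic if $E$ is a line. In both cases $\langle S\rangle$ is virtually abelian. \qed

\begin{thebibliography}{EMO}\small
\bibitem[ANS]{ANS} C. Abbott, T. Ng, D. Spriano, Hierarchically hyperbolic groups and uniform exponential growth, Math. Z. 306 (2024).
\bibitem[BCL]{BCL} U. Bader, P.-E. Caprace, J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, J. Amer. Math. Soc. 32 (2019).
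\bibitem[BKS]{BKS} M. Bestvina, B. Kleiner, M. Sageev, Quasiflats in CAT(0) 2-complexes, Algebr. Geom. Topol. 16 (2016).
\bibitem[BF]{BF} E. Breuillard, K. Fujiwara, On the joint spectral radius for isometries of non-positively curved spaces and uniform growth, Ann. Inst. Fourier 71 (2021).
\bibitem[BG]{BG} E. Breuillard, T. Gelander, Uniform independence in linear groups, Invent. Math. 173 (2008).
\bibitem[Br]{Br} M. Bridson, On the semisimplicity of polyhedral isometries, Proc. Amer. Math. Soc. 127 (1999).
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CL]{CL} P.-E. Caprace, A. Lytchak, At infinity of finite-dimensional CAT(0) spaces, Math. Ann. 346 (2010).
\bibitem[CD]{CD} R. Charney, M. Davis, The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups, J. Amer. Math. Soc. 8 (1995).
\bibitem[Ch]{Ch} I. Chiswell, \emph{Introduction to $\Lambda$-trees}, World Scientific, 2001.
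\bibitem[CM]{CM} M. Culler, J. Morgan, Group actions on $\R$-trees, Proc. London Math. Soc. 55 (1987).
\bibitem[EMO]{EMO} A. Eskin, S. Mozes, H. Oh, On uniform exponential growth for linear groups, Invent. Math. 160 (2005).
\bibitem[GJN]{GJN} R. Gupta, K. Jankiewicz, T. Ng, Groups acting on CAT(0) cube complexes with uniform exponential growth, Algebr. Geom. Topol. 23 (2023).
\bibitem[I]{I} H. Izeki, Isometric group actions with vanishing rate of escape on CAT(0) spaces, Geom. Funct. Anal. 33 (2023).
\bibitem[IK]{IK} H. Izeki, A. Karlsson, Torsion groups of subexponential growth cannot act on finite-dimensional CAT(0) spaces without a fixed point, Comment. Math. Helv.
\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, Morse actions of discrete groups on symmetric spaces, arXiv:1403.7671.
\bibitem[KS]{KS} A. Kar, M. Sageev, Uniform exponential growth for CAT(0) square complexes, Algebr. Geom. Topol. 19 (2019).
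\bibitem[Kl]{Kl} B. Kleiner, The local structure of length spaces with curvature bounded above, Math. Z. 231 (1999).
\bibitem[Ko]{Ko} M. Koubi, Croissance uniforme dans les groupes hyperboliques, Ann. Inst. Fourier 48 (1998).
\bibitem[Ma]{Ma} A. Martin, The Tits alternative for two-dimensional Artin groups and Wise's power alternative, J. Algebra 656 (2024).
\bibitem[MW]{MW} J. McCammond, D. Wise, Fans and ladders in small cancellation theory, Proc. London Math. Soc. 84 (2002).
\bibitem[OP]{OP} D. Osajda, P. Przytycki, Tits Alternative for 2-dimensional CAT(0) complexes, Forum Math. Pi 10 (2022).
\bibitem[X]{X} X. Xie, Groups acting on CAT(0) square complexes, Geom. Dedicata 109 (2004).
\end{thebibliography}

\end{document}
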